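\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\mathfrak k}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\title[CMC hypersurfaces with a volume constraint]{Infinitely many constant mean curvature hypersurfaces with a volume constraint:\\ every volume in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every closed Riemannian four-manifold, every volume is enclosed by infinitely many smooth embedded hypersurfaces of constant mean curvature. This settles in dimension four a conjecture of Mazurowski and Zhou, and the half-volume analogue of Yau's conjecture. In any dimension $N\ge4$ the conclusion holds whenever one of the two volume fractions is below the density of the best lattice sphere packing of $\R^N$.
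\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Formulation of the problem $(\mathrm P_V)$}
Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $N$, and let $0<V<|M|$. Problem $(\mathrm P_V)$ asks for open sets $\Omega\subset M$ such that
\[
|\Omega|=V,\qquad \partial\Omega\text{ is smooth, embedded, and has constant mean curvature.}
\]
The mean curvature $H$ is the sum of the principal curvatures for the outward normal. The boundary may be disconnected, but $H$ must be the same on all components. The solutions are thus the smooth critical points of the perimeter at fixed volume. Problem $(\mathrm P_V)$ is the limit, as $\ell\to0$, of the van der Waals--Allen--Cahn--Hilliard problem
\begin{equation}\label{CH}
-\ell^2\Delta u+W'(u)=\mathrm{const},\qquad \int_Mu=2V-|M|,
\end{equation}
where $W(u)=\frac12(1-u^2)^2$.

Benci, Nardulli and Piccione \cite{BNP} counted solutions of the diffuse problem for small volume by means of the topology of the domain. Their stated aim was a multiplicity theorem for constant mean curvature hypersurfaces. Closed manifolds are treated in \cite{BCNOP}. The corresponding hypersurfaces are small spheres, studied in \cite{Ye,PX}. For $3\le N\le7$ much more is conjectured:
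\begin{itemize}
\item[(A)] Problem $(\mathrm P_V)$ has at least two solutions for every $V$ (Mazurowski and Zhou \cite{MZ});
\item[(B)] it has infinitely many for $V=\frac12|M|$ (stated in \cite{Ta} as an analogue of Yau's conjecture).
\end{itemize}
Mazurowski and Zhou proved (B), with almost embedded boundaries, for $N\le5$ when $g$ is generic or has positive Ricci curvature. Jiao and Zhu \cite{JZ} give a quantitative version and note that \cite{CHL} allows $N=6$. These arguments use the symmetry $\Omega\mapsto M\setminus\Omega$, which is available only at half volume. The min-max theory of \cite{ZZ} prescribes $H$ and does not control $V$.

\subsection{Statement of the existence results}
Let $\Delta_N$ be the largest density of a lattice packing of $\R^N$ by equal balls.

\begin{theorem}\label{main}
Let $N\ge4$ and $0<V<\Delta_N|M|$. For every sufficiently large $H_0$, Problem $(\mathrm P_V)$ has a solution whose mean curvature is $H_0+o(1)$ as $H_0\to\infty$.
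\end{theorem}

The complement of a solution of $(\mathrm P_V)$ solves $(\mathrm P_{|M|-V})$. The lattice $D_4$ has density $\pi^2/16>\frac12$ \cite{CS}. Therefore:

\begin{corollary}
If $N=4$, then for every metric and every $V\in\left]0,|M|\right[$, Problem $(\mathrm P_V)$ has infinitely many solutions. In particular \emph{(A)} and \emph{(B)} hold in dimension four.
\end{corollary}

For the diffuse problem we obtain the following consequence.

\begin{theorem}\label{diffuse}
Let $N\ge4$ and $0<\min\{\theta,1-\theta\}<\Delta_N$. For a residual set of smooth metrics on $M$ and every $k$, there is $E>0$ with the following property. For all small $\ell$, problem \eqref{CH} with $V=\theta|M|$ has at least $k$ solutions with $\int_M\frac\ell2|\nabla u|^2+\frac1\ell W(u)\le E$.
\end{theorem}

\subsection{A brief discussion on the assumptions}
Theorem~\ref{main} assumes nothing about the metric, and its hypersurfaces are smooth also for $N\ge8$. They have many components. For $N=5,6,7,8$ one has $\Delta_N>0.465$, $0.372$, $0.295$, $0.253$. For $N\ge5$ the fractions between $\Delta_N$ and $1-\Delta_N$ are not reached, so in these dimensions we prove (A) only in part and we do not prove (B). We do not treat $N=3$, where the necks obey a different law.

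\subsection{The method}
We join about $\eps^{-N}$ spheres of radius $\eps$ by small necks. A neck acts as a spring that can only pull, so a chain of spheres behaves as a rope. In units of the radius, the curvature of $M$ exerts a force of order $\eps^3$ on each sphere. The total load is unbounded, whereas one rope carries a bounded force.

We therefore build slightly fewer than $\eps^{2-N}$ disjoint suspension structures. In each one, densely packed parallel \emph{hangers} hold nearly all the volume. They are stretched between \emph{cables}, which are tied by \emph{stays} to a sparse rigid \emph{frame} spread over $M$. The frames are chosen at random, so that few of them collide. A priori estimates and Brouwer degree then produce an exact equilibrium.

Gluing spheres along balanced graphs goes back to Kapouleas \cite{Ka}; see also \cite{MP,BK}, and \cite{KKS} for the flux formula. The closest constructions in Riemannian manifolds are those of Butscher and Mazzeo \cite{BM} and of Butscher \cite{Bu}. Their hypersurfaces condense on curves, so the enclosed volume tends to zero. Appendix~\ref{app} follows these methods, with estimates that are uniform in the graph and allow necks of very different sizes. Self-stressed frames come from rigidity theory \cite{Co}, and the random selection is the deletion method \cite{AS}.

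\section{Notation and preliminary facts}

We write $n=N-1\ge3$, and $\omega_N$ for the volume of the unit ball. The space of Killing fields of $M$ is denoted by $\kk$. Unless we speak of $g$-length, we measure in $g_\eps=\eps^{-2}g$. Nearby tangent spaces are identified by parallel transport. Two normal charts centred at a bounded distance differ, on bounded sets, by a Euclidean motion and an error $O(\eps^2)$.

\subsection{Delaunay hypersurfaces}
For small $f>0$ consider the embedded rotational hypersurface with $H=n$ whose unit speed profile $(r,z)$ satisfies $r^{n-1}z'-r^n=f$. Let $\gamma(f)$ be its neck radius and $P(f)$ its period. A vector $\Phi$, called the \emph{force}, records the axis and the number $f=|\Phi|$. The centres of consecutive bulges differ by
\[
\chi(\Phi)=P(|\Phi|)\,\Phi/|\Phi|.
\]

\begin{lemma}\label{del}
As $f\to0$ we have $\gamma\sim f^{1/(n-1)}$, $P-2\asymp fP'\asymp\gamma$, and $(f\partial_f)^kP=O(\gamma)$ for $k\ge1$. Away from its poles, a bulge is a graph over the unit sphere which depends on $\Phi$ in a Lipschitz way, in every $C^k$, up to $\Phi=0$. For $2\gamma\le r\le\frac12$, half of a neck is the graph of a function $Z_f$ with $|\nabla^k(Z_f-Z_0)|\le C_kfr^{2-n-k}$, where $Z_0$ describes the sphere.
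\end{lemma}

\begin{proof}
The slope of the profile is $A(r+fr^{1-n})$, where $A(t)=t/\sqrt{1-t^2}$. The part $r\ge\frac12$ depends smoothly on $f$. This gives the last two statements. Since $f=\gamma^{n-1}(1-\gamma)$, the part $r\le\frac12$ contributes to $\frac12P-1$ the amount
\[
\gamma\int_1^{1/(2\gamma)}\big[A(\gamma t+(1-\gamma)t^{1-n})-A(\gamma t)\big]dt-\int_0^\gamma A .
\]
As $n\ge3$, dominated convergence shows that the first integral tends to $\int_1^\infty A(t^{1-n})dt\in\left]0,\infty\right[$, and that its derivatives $(\gamma\partial_\gamma)^k$ tend to zero.
\end{proof}

The differential $D=D\chi(\Phi)$ has eigenvalue $P/f$ on $\Phi^\perp$ and eigenvalue $P'\asymp\gamma/f$ along $\Phi$. For $|\varphi|\le f/2$,
\begin{equation}\label{taylor}
|\chi(\Phi+\varphi)-\chi(\Phi)-D\varphi|\le C\min\{|\varphi|^2/f^2,\ |D\varphi|^2/\gamma\}.
\end{equation}

\subsection{The catenoid}
We use scale invariant H\"older norms with weights $r^{\beta_\pm}$ on the two ends of the $n$-dimensional catenoid. If $\beta_\pm\notin\mathbb Z$, its Jacobi operator $C^{2,1/2}_{\beta_\pm}\to C^{0,1/2}_{\beta_\pm-2}$ is Fredholm. Its cokernel consists of the Jacobi fields that are $O(r^{2-n-\beta_\pm})$ \cite{Ma}. The only Jacobi fields tending to zero on both ends are the horizontal translations, and these decay exactly like $r^{1-n}$ (see \cite{FP}). Hence:

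\begin{lemma}\label{cat}
The Jacobi operator has a bounded rotation equivariant right inverse for $(\beta_+,\beta_-)=(\frac32,\frac32)$ and for $(\beta_+,\beta_-)=(\frac32,\frac52-n)$.
\end{lemma}

\subsection{Lattices}

\begin{lemma}\label{lattice}
Given $\theta<\Delta_N$ and $d_0>0$, there are $\eta>0$ and a lattice with basis $e_1,\dots,e_{N-2},e,e'$ such that:
\begin{itemize}
\item $|e|=|e'|=2$, and every lattice vector other than $0,\pm e,\pm e'$ is longer than $2+4\eta$;
\item the unit balls centred at the lattice points have density greater than $\theta$;
\item the lines $\sum k_le_l+\R e$, $k\in\mathbb Z^{N-2}$, are at mutual distance at least $d_0$.
\end{itemize}
\end{lemma}

\begin{proof}
A densest lattice has two independent shortest vectors $e,e'$ \cite{CS}. They generate all lattice points of their plane, so they extend to a basis. Stretch the orthogonal complement of the plane slightly. If the lines $\R e$, $\R e'$ meet at $60^\circ$, increase this angle by a much smaller amount. Finally replace $e_l$ by $e_l+Q^le'$, with $Q$ a large integer. For large $|k|$ the last property comes from the component orthogonal to the plane. For the finitely many other $k\neq0$ it comes from $|\sum k_lQ^l|\ge Q$.
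\end{proof}

\section{The auxiliary problem}

\subsection{Networks of spheres}
Fix a finite graph. A \emph{state} $z$ consists of points $x_v\in M$ and of a force $\Phi_{vw}\in T_{x_v}M$ for each edge. Here $\Phi_{wv}$ is the parallel transport of $-\Phi_{vw}$. The \emph{defects} of $z$ are
\[
\xi_{vw}=\exp_{x_v}^{-1}(x_w)-\chi(\Phi_{vw}),\qquad
\zeta_v=\sum_w\Phi_{vw}+\eps^3G(x_v),
\]
with one orientation chosen for each edge. The smooth field $G$ is defined in Appendix~\ref{app}. We only use that it is determined by $g$, with $|\nabla^kG|\le C_k\eps^k$.

Some vertices are declared \emph{straight}, and two edges are \emph{marked} at each of them. At the other vertices no edge is marked. Fix numbers $f_{vw}=f_{wv}>0$ and put $f_v=\max_wf_{vw}$. A \emph{weight} is a family $\mu_v\ge\eps^2$ such that, for every edge $vw$,
\begin{equation}\label{weight}
\begin{aligned}
&\mu_v\ge f_{vw}\mu_w;\\
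&\mu_v\ge f_{vw}&&\text{if $vw$ is not marked at $v$};\\
&\mu_w\ge f_v&&\text{if $v$ is straight and $vw$ is not marked at $v$}.
\end{aligned}
\end{equation}
Let $\mathcal Z$ be a compact set of states in which each $x_v$ stays in a small $g$-ball, $\frac12f_{vw}\le|\Phi_{vw}|\le2f_{vw}$, and the forces at each vertex make angles of at least $45^\circ$.

\begin{proposition}\label{glue}
There are $f_*,C>0$, depending only on $(M,g)$, such that the following holds if $\eps$ and all $f_v,\mu_v$ are at most $f_*$. There are a closed ball $\mathcal A$ in a finite dimensional normed space and continuous maps $\xi^*,\zeta^*,\alpha^*$ on $\mathcal Z\times\mathcal A$, with $\alpha^*\in\mathcal A$ and
\begin{equation}\label{star}
|\xi^*_{vw}|\le C(\mu_v+\mu_w),\qquad|\zeta^*_v|\le C\eps^2(f_v+\mu_v).
\end{equation}
Suppose that at $(z,\alpha)$ we have $\alpha=\alpha^*$, $\xi=\xi^*$, and $\zeta_v=\zeta_v^*$ at the straight vertices. Then there is a closed immersed hypersurface $\Sigma=\bigcup_v\Sigma_v$ with the following properties.
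\begin{enumerate}
\item In normal coordinates at $x_v$,
\[
\zeta_v-\zeta^*_v=-|S^{n-1}|^{-1}\int_{\Sigma_v}(H-n)\nu .
\]
If this vector vanishes, then $H\equiv n$ on $\Sigma_v$.
\item The enclosed volume is $\sum_v\big(\omega_N+O(f_v+\mu_v)\big)$.
\item Put $\sigma_v=\gamma(f_v)+\mu_v$. If $\dist(x_v,x_w)>2+C(\sigma_v+\sigma_w)$ for all distinct nonadjacent $v,w$, then $\Sigma$ is an embedded boundary.
\end{enumerate}
All these objects depend continuously on $(z,\alpha)$ and on $\eps$.
\end{proposition}

The proof is given in Appendix~\ref{app}.

\subsection{Rings}
Only boundedly many ropes can meet at one sphere. The next lemma replaces a vertex of high degree by a polygon.

\begin{lemma}\label{ring}
The uniform probability measure on $S^{N-1}$ has a weak open neighbourhood $\mathcal U$ with the following property. Let $F_j\in\R^N$ be finitely many pairwise noncollinear vectors, with $\sum F_j=0$ and $\sum|F_j|\delta_{F_j/|F_j|}\in\mathcal U$. In a suitable cyclic order there are vectors $T_j$, with $T_{j+1}=T_j-F_j$, and a closed polygon with vertices $z_j$ such that:
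\begin{itemize}
\item $z_j-z_{j-1}$ is a positive multiple of $T_j$;
\item $-T_j,T_{j+1},F_j$ make mutual angles of at least $70^\circ$;
\item the sides and the rays $z_j+\R_+F_j$ meet only at common endpoints.
\end{itemize}
\end{lemma}

\begin{proof}
Divide $S^{N-1}$ into small cells with null boundaries, symmetrically under $x\mapsto-x$. Let $m_c$ be the integral of $x$ over the cell $c$. Take a smooth curve on the sphere that passes within $1^\circ$ of every point. Approximate it by a polygonal path with short sides, each parallel to some $m_c$ and within $10^\circ$ of the tangent. Run through this path forth and back twice.

Shrink the picture until the total length is less than $\min|m_c|$. At a point nearly orthogonal to $m_c$, insert short sides going forth and back along $m_c$, until the sides in the direction of $m_c$ add up to $m_c$.

If $\mathcal U$ is small, the vectors $-F_j$ that point into $c$ can be distributed among these sides so that their sums approximate the sides as well as we wish. The partial sums $T_j$ then follow the path. This gives the angles, and it places $0$ in the interior of the convex hull of the $T_j$. So $\sum a_jT_j=0$ for some $a_j>0$, which defines the polygon.

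After a small common translation of the $T_j$, each triple $F_{j-1},T_j,F_j$ is linearly independent. Consider two pieces, sides or rays, without a common endpoint. Let $\Pi$ be the span of their directions. Two arcs of sides separate them. By the independence of the triples, each arc contains a side with $T_j\notin\Pi$. One arc contains a whole run through the path, so its sides span $\R^N$. We can therefore vary a length $a_j$ in the other arc and keep the polygon closed. It follows that the two pieces meet only when $(a_j)$ lies in a proper subspace of $\{\sum a_jT_j=0\}$. A generic choice works for all pairs.
\end{proof}

Such a \emph{ring} persists under small changes of the $F_j$ that preserve $\sum F_j=0$.

\subsection{Frames}
In this subsection we use the metric $g$. A \emph{frame} is a finite set of points $p_a$, some pairs of which are joined by short geodesics. Let $\nu_{ab}$ be the unit vector at $p_a$ pointing to $p_b$. A displacement $u=(u_a)$ changes the lengths, to first order, by
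\[
(Bu)_{ab}=-\langle\nu_{ab},u_a\rangle-\langle\nu_{ba},u_b\rangle .
\]
The frame is \emph{rigid} if restriction is an isomorphism $\kk\to\ker B$. In that case every system of forces orthogonal to $\kk$ is produced by real tensions on the edges. Tensions $t_{ab}$ are \emph{balanced} if $\sum_bt_{ab}\nu_{ab}=0$ for all $a$.

\begin{lemma}\label{frame}
For every small $\ell_0$ there are arbitrarily dense rigid frames, with edges of length in $[\ell_0,2\ell_0]$, that carry positive balanced tensions with the following property: at each vertex a multiple of $\sum_bt_{ab}\delta_{\nu_{ab}}$ lies in $\mathcal U$. This persists when the vertices are moved slightly.
\end{lemma}

\begin{proof}
Take a smooth probability density on $\R$ which is positive exactly on $\left]\ell_0,2\ell_0\right[$. Push its product with the Liouville measure forward by $(p,\nu,t)\mapsto(p,\exp_pt\nu)$. The result has a smooth density $k(p,q)$. It is symmetric, because the Liouville measure is invariant under the geodesic flow and under reversal. At each $p$ the direction $\nu_{pq}$ is uniformly distributed for $k(p,q)dq$, which we normalize to have mass one.

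The operator
\[
\mathbf Au(p)=\int k(p,q)\,\nu_{pq}\big(\langle\nu_{pq},u(p)\rangle+\langle\nu_{qp},u(q)\rangle\big)dq
\]
is $\frac1NI$ plus a smoothing operator, and $\langle\mathbf Au,u\rangle=\frac12\iint k\,(Bu)^2$. An element $u$ of its kernel is smooth. Along every geodesic $c$, the function $\langle u,\dot c\rangle$ is constant on $\left]\ell_0,2\ell_0\right[$. Thus $\ker\mathbf A=\kk$.

Divide $M$ into small cells of volumes $V_a$ and choose $p_a$ in each cell. Put $t^0_{ab}=k(p_a,p_b)V_aV_b$, and join $p_a$ to $p_b$ when this is positive. Let $\mathbf A'$ be the Riemann sum version of $\mathbf A$. It is symmetric for the weights $V_a$ and vanishes on $\kk$. For fine partitions, $\|u\|_\infty\le C\|\mathbf A'u\|_\infty$ when $u\perp\kk$. Otherwise the Arzel\`a--Ascoli theorem would give a nonzero element of $\ker\mathbf A$ orthogonal to $\kk$. Hence the frame is rigid.

The field $V_a^{-1}\sum_bt^0_{ab}\nu_{ab}$ is orthogonal to $\kk$ and tends to zero uniformly. So it equals $\mathbf A'u$ with $\|u\|_\infty\to0$, and $t=t^0(1+Bu)$ has the required properties. Persistence follows because $\ker B$ always contains $\kk$, so that $B$ has locally constant rank.
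\end{proof}

\section{Proof of the main results}

We choose, in this order: a lattice as in Lemma~\ref{lattice}, with $\theta=V/|M|$ and $d_0=d_0(N)$ large; small numbers $\delta$ and $s$; a frame; a small $f_0$; a large $R_0$. Then we let $\eps\to0$. We may assume that $\eta$ is smaller than any given dimensional constant. Constants $C$ depend only on $(M,g)$ and the lattice. Constants $C_*$ may depend on everything except $\eps$.

Put
\begin{gather*}
\lambda=\eps^{1/(100N)},\qquad S=s/\eps,\qquad L=\log(1/\eps),\\
\gamma(f_1)=\lambda^{1.9},\qquad f_2=\eps^{5/4},\qquad m^{N-2}\sim\lambda^{-1.1},\qquad R\sim\lambda^{-2.4},
\end{gather*}
where $m$, $\delta m$ and $R$ are integers. The tensions will be of order $f_0$ on frames, $f_1$ on cables and stays, and $f_2$ on hangers. In this section $o(1)$ means $O(\lambda^c)$ for some $c>0$, so it absorbs powers of $L$. Since $n\ge3$,
\begin{equation}\label{scales}
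\begin{gathered}
m^{N-2}f_1R=o(1),\qquad m^{N-2}f_1/\gamma(f_1)=o(1),\qquad\lambda m=o(1),\\
f_2/(\eps f_1)\le\eps^{1/5}\lambda^{10},\qquad\lambda^2+f_1+\gamma(f_2)=o(\gamma(f_1)).
\end{gathered}
\end{equation}

\subsection{Hangers and cables}
Place the lattice in $T_pM$. For $(k,i,h)\in\R^{N-2}\times\R\times\R$, consider the geodesic starting at $\exp_p(\sum k_le_l+he')$ whose velocity is the parallel transport of $e$. Let $c(k,i,h)$ be its point at time $i$. The image of $[-(1+4\delta)S,(1+4\delta)S]^N$ is a \emph{block}. On it, the partial derivatives of $c$ differ from the lattice basis by $O(s)$. For small $s$, by tiling small coordinate patches, we find finitely many disjoint blocks that cover all but a fraction $\delta$ of $M$. They do not depend on $\eps$.

Cut the range $|h|\le S$ into intervals of length $\lambda S$. Each one gives a \emph{plate}, with heights $h_-$ (the lower endpoint) and $h_+=h_-+(1-\delta)\lambda S$.

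Let $x_\pm$ be points at a distance comparable to $\lambda S$. The system
\begin{equation}\label{hang}
\dot x=\chi(\Phi),\qquad\dot\Phi=-\eps^3G(x),\qquad|\Phi(0)|=f_2,
\end{equation}
is, after rescaling, a smooth perturbation of size $O(\eps^{3/4})$ of the geodesic equation. So it has a unique solution from $x_-$ to $x_+$ near the geodesic, with some duration $T$. Put $\Theta_-=\Phi(0)$ and $\Theta_+=-\Phi(T)$. For each plate and each $k$, define two curves $c_\pm(k,i)$ by
\begin{equation}\label{cab}
\partial_ic_\pm=\chi(\Phi_\pm),\qquad\nabla_i\Phi_\pm=-(1-\delta)\mathbf 1_{|i|\le S}\,\Theta_\pm(c_-,c_+),
\end{equation}
starting at $c(k,0,h_\pm)$ with force $\frac12f_1\partial_ic$.

By \eqref{scales} these curves differ from the geodesics $c(k,\frac12P(f_1)i,h_\pm)$ by $O(\eps^{1/5})$ in $C^2$, after all variables are rescaled by $S$. They sweep two hypersurfaces, the \emph{layers} of the plate. Let $\mathbf X(k,i,t)$, $0\le t\le1$, be the solution of \eqref{hang} from $c_-(k,i)$ to $c_+(k,i)$, at time $tT$. The vectors $\partial_k\mathbf X$, $\partial_i\mathbf X$, $T^{-1}\partial_t\mathbf X$ differ from the lattice basis by $O(s)$. Also $|\nabla_{k,i}T|\le C\lambda$. Different plates are at distance at least $\lambda S/C_*$.

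Cut the range $|k|_\infty\le S$ into cubes of side $m$. In each, keep the concentric \emph{inner cube} of side $(1-\delta)m$. A \emph{group} is an inner cube in a plate, and its \emph{sheets} are its integer points $k$. The number of groups is
\begin{equation}\label{groups}
\mathcal N\asymp\eps^{2-N}\lambda^{0.1}.
\end{equation}
Cut $|i|\le S$ into runs of $m$ integers, and call the first $(1-\delta)m$ of each run \emph{active}. Each sheet will have two cables, and one hanger for each active $i$. The hangers of one group and one run form a \emph{bundle}.

\subsection{Choice of the frames}\label{choice}
Fix unit vectors $n_1,\dots,n_N\perp e$ that form a regular simplex. We choose them so that their components normal to $\operatorname{span}(e_1,\dots,e_{N-2},e)$ are, in absolute value, bounded below by a dimensional constant. Put $b_l=(n_l-\frac12e)/\sqrt2$. The directions $\pm b_l$ are transverse to the layers, and their mutual angles exceed $60^\circ$. They are used at the end $i>0$ of a block. At the other end replace $e$ by $-e$.

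Take $\ell_1\ll\delta s$. Take a frame as in Lemma~\ref{frame}, the \emph{core}, whose mesh is much smaller than $\ell_1$. Its vertices are called \emph{hubs}, and each may move in a $g$-ball of small radius $w$. The pairs $(k,h)/S$ whose geodesic $c(k,\cdot,h)$ meets a core edge form a compact null set. So, for small $w$, we may discard a fraction $\delta$ of the groups and assume that the others stay at a positive $g$-distance from all possible positions of the core.

For each remaining group, choose independently and uniformly: the positions of its own copy of the hubs, a point $k_0$ of its inner cube, and two numbers $i_0\in\pm[(1+\delta)S,(1+2\delta)S]$. The four points $Y=c_\pm(k_0,i_0)$ are its \emph{stars}. Join each star by $2N$ \emph{arms} to hubs at $g$-distance about $\ell_1$, in directions close to the $\pm b_l$. These $8N$ hubs are distinct, and they are selected in a piecewise constant way as functions of $(k_0,i_0,h_-)/S$. The arms lie in the block, at a positive $g$-distance from all hangers. The enlarged frame is still rigid.

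As $\eps\to0$ the two stars at each end merge. Call the limit configuration \emph{generic} if:
\begin{itemize}
\item edges meet only at common endpoints, and are not collinear there;
\item at each end, $\partial_hc$ is not coplanar with two arms of different stars, nor with an arm and $\partial_ic$.
\end{itemize}
These conditions are open. They hold almost surely, since each of them can be achieved by moving a single hub off a null set. Discarding an expected fraction $\delta$ of the groups, we may assume that all configurations lie in a fixed compact set of generic ones.

Give the arms small positive tensions, balanced at the stars. The resulting forces on the hubs are orthogonal to $\kk$, so a small change of the core tensions restores balance. Lemma~\ref{ring} then provides a ring at each hub. By compactness, the rigidity constants, the ratios of the tensions and the shapes of the rings are uniformly controlled. We scale the tensions so that the largest is $\frac12f_0$.

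\begin{lemma}\label{avoid}
One can make these choices, discard at most a fraction $3\delta$ of the groups in all, and remove a fraction $\delta$ of the sheets of each remaining group, so that the following holds. No frame edge of one group comes within distance $L$ of a frame edge or a cable of another group, or within distance $10R$ of a star of another group.
\end{lemma}

\begin{proof}
Fix the choices for one group, and let $\Gamma$ be one of its frame edges or cables. Consider a frame edge of another group, and condition on its initial point, a hub or a star. Its other endpoint is uniform in a $g$-ball. So it meets a ball of radius $\varrho$, at distance $t$ from the initial point, with probability at most $C_*(\varrho/t)^{N-1}$. Cover $\Gamma$ by balls. If the initial point is at distance $t$ from $\Gamma$, the edge comes within $L$ of $\Gamma$ with probability at most $C_*(L/t)^{N-2}$.

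When $\Gamma$ is a cable, we may ignore the stars in its own layer. Indeed they are at distance at least $m/C_*$ from $\Gamma$, and their arms leave the layer transversally. The expected number of all other initial points within distance $t$ of $\Gamma$ is at most
\begin{equation}\label{count}
C_*\mathcal N(\eps t)^{N-1}.
\end{equation}
For hubs this is clear. The stars have density at most $C_*\eps m^{2-N}$ on each layer, and the layers are $\lambda S/C_*$ apart. An arm crosses them transversally, a cable stays $\lambda S/C_*$ away from the other layers, and a core edge stays far from all stars. This gives \eqref{count} in each case.

Integrating over $t\le C/\eps$, we find that $\Gamma$ is approached with probability at most $C_*\mathcal N(\eps L)^{N-2}$. This is $o(1)$ by \eqref{groups}. The bound \eqref{count} also holds, for all initial points, when $\Gamma$ is a star. So a star is approached within $10R$ with probability at most $C_*\mathcal N(\eps R)^{N-1}L=o(1)$.

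By Markov's inequality, with probability $1-o(1)$ no edge or star of the group is approached, and fewer than a fraction $\delta$ of its sheets are. Keep the groups for which this happens, and remove a fraction $\delta$ of their sheets, including those approached. Some outcome is at least as good as the average.
\end{proof}

\subsection{The reference network}
We now define a connected graph and a state $z^0$ for each remaining group. The graph is a union of paths, called \emph{ropes}. Their interior vertices are straight, with the two edges of the rope marked.

\emph{Hangers.} For each bundle choose an integer $J$ within $1$ of one of its durations $T$. These durations differ by $O(\lambda m)=o(1)$. The vertices of a hanger are $\mathbf X(k,i,j/J)$, $0\le j\le J$, and its forces are those of \eqref{hang}.

\emph{Cables.} Their vertices are $c_\pm(k,i)$, $i\in\mathbb Z$. Number the sheets of the group by $q=1,2,\dots$. At each end, stop both cables of the $q$-th sheet $R+q\lfloor\lambda^{-1.25}\rfloor$ steps before the stars. This number is $R(1+o(1))$. Define the forces recursively from $i=0$ by requiring $\zeta=0$. They differ from those of \eqref{cab} by $O(mf_2)$.

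\emph{Frames.} The cables ending near a star exert a total force $O(m^{N-2}f_1)=o(1)$. By rigidity we can change the tensions by $o(1)$ so that these forces are balanced at the stars, while the resultant at each hub is the value of one Killing field $X^0$.

Replace each hub by its ring, dilated by $R_0$, and distinguish one vertex of each ring. The sides carry the forces $T_j$, recomputed from the corrected tensions, and the resultant $X^0$ is left at the distinguished vertex. Move the ends of the frame edges to the corresponding ring vertices. On a side or edge of tension $f$, place vertices at spacing as close as possible to $P(f)$. On the \emph{inner part} of an arm, meaning its first $R$ edges, use the exact spacing. Core edges and outer parts of arms are called \emph{long ropes}.

\emph{Stays.} From each cable end drop perpendiculars to the $N$ arms with directions close to the $b_l$. They have length comparable to $R$ and directions close to $(n_l+\frac12e)/\sqrt2$. As a vertex of the arm moves a distance $C\sqrt R$ away from the foot, its distance from the cable end grows by more than $2$, in steps $O(R^{-1/2})$. Choose a vertex for which this distance is within $O(R^{-1/2})$ of an even integer, and join it to the cable end by a rope.

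The $N$ stays of a cable end balance it with positive tensions comparable to $f_1$. Different stays use different vertices, because $\sqrt R=o(\lambda^{-1.25})$. Add the force of each stay to the forces along the arm between its foot and the star, so that the foot is balanced.

\smallskip
Put $f_{vw}=|\Phi^0_{vw}|$, and let $\mu$ be the smallest weight. By \eqref{weight} it decays geometrically away from ends of ropes, down to $\eps^2$. Its sum is $O(f_0)$ along any rope, $o(1)$ along a cable and $O(f_1)$ along a hanger. The two vertices of a hanger adjacent to the cables have weight comparable to $f_1$. We call them \emph{end beads}. The other vertices of a hanger have weight $O(f_2)$.

For a hanger or a cable with $J$ edges and tension about $f$, put
\[
E=\sum|\xi|+\frac Jf\sum|\zeta|,
\]
where the second sum runs over the interior vertices other than end beads. A family $(\xi,\zeta)$ is \emph{admissible} if:
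\begin{itemize}
\item $E\le C$ on each hanger, $|\zeta|\le C\eps^2f_1$ at end beads, and $E\le Cs$ on each cable;
\item $\sum|\xi|\le Cf_0$ on each stay and each inner arm;
\item $\sum|\xi|\le C$ on each ring side and each long rope;
\item $\sum|\zeta|\le C_*\eps$ over all remaining vertices of the group.
\end{itemize}

We add to the state an unknown $X\in\kk$, with reference value $X^0$. Let $\mathcal R(z)$ be the family of defects, with $X(x_v)$ subtracted from $\zeta_v$ at the distinguished vertices.

\emph{The family $\mathcal R(z^0)$ is admissible.} On hangers, ring sides and long ropes, the rounding of the number of vertices contributes $O(1)$ to $\sum|\xi|$. On cables, stays and inner arms this sum is, respectively, $O(Smf_2/f_1)$, $O(R^{-1/2}+R\gamma(f_1))$ before the adjustment below, and $O(Rm^{N-2}f_1/f_0)$. The term $R\gamma(f_1)$ is the elastic elongation of a stay, and it is removed by the following adjustment. In choosing the foot, replace ``even integer'' by ``multiple of $P(f')$'', where $f'$ is the tension computed for exactly perpendicular stays. The actual tension is $f'(1+O(R^{-1/2}))$. So the sum on a stay becomes $O(R^{-1/2}+\sqrt R\,\gamma(f_1))$. All three sums are then $o(1)$. Moving the ends of the frame edges creates defects $O(C_*\eps)$ at ring vertices and stars. The remaining errors come from discretizing \eqref{hang}, from $\eps^3G$, and from holonomy over distances $O(R)$. They are smaller.

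\emph{The family $(\xi^*,\zeta^*)$ is admissible}, by \eqref{star}. On hangers it satisfies the better bound
\begin{equation}\label{better}
E\le C(f_1+\lambda^2).
\end{equation}

\subsection{A priori estimates}
Describe a state by the displacements $u_v=\exp^{-1}_{x^0_v}x_v$, the changes $\varphi_{vw}$ of the forces, and $X-X^0$. We require the displacements of the distinguished vertices to be orthogonal to $\kk$. Then $\mathcal R$ maps between spaces of equal dimension. Let $\|z\|$ be the norm in these variables whose closed unit ball $\overline{\mathcal O}$ is given by
\[
\begin{array}{ll}
|u|\le L,\quad|X-X^0|\le\eps L,&\\
|\varphi|\le\eps^{1/2}f_2&\text{on the two end edges of a hanger},\\
J\,|D\chi(\Phi^0)\varphi|\le L&\text{on its other edges},\\
|\varphi|\le\eps^{2/3}f_1&\text{on cables},\\
|\varphi|\le f_1/R\ \text{ and }\ |\varphi|\le\lambda/R&\text{on stays and on inner arms, respectively},\\
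|\varphi|\le R_0^{-1/2}\ \text{ and }\ |\varphi|\le\eps L&\text{on ring sides and on long ropes, respectively}.
\end{array}
\]
Proposition~\ref{glue} applies on $\overline{\mathcal O}$.

\begin{proposition}\label{apriori}
Let $z\in\overline{\mathcal O}$ and $0\le t\le1$. Suppose that $\mathcal R(z)-\mathcal R(z^0)$ is $t$ times a difference of admissible families. Then $\|z\|\le t/2$ and $|u|\le C_*t$.
\end{proposition}

\begin{proof}
Use a parallel frame along each reference rope. If its tension is about $f$, then
\begin{equation}\label{lin}
\begin{aligned}
u_{j+1}-u_j&=D_j\varphi_j+\tilde\xi_j,\\
\varphi_j-\varphi_{j-1}+\varphi_j^{\rm side}&=\eps^2f\mathsf R_ju_j+\tilde\zeta_j .
\end{aligned}
\end{equation}
Here $D_j=D\chi(\Phi_j^0)$, the bounded matrices $\mathsf R_j$ come from the curvature of $M$, and $\varphi^{\rm side}_j$ comes from a rope ending at the vertex $j$, if there is one.

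The pair $(\tilde\xi,\tilde\zeta)$ is $\mathcal R(z)-\mathcal R(z^0)$ plus Taylor remainders. Up to powers of $L$, these are bounded by \eqref{taylor} and $\eps^2|u|$ in the first equation, and by
\[
\eps^2f|u_{j+1}-u_j|+\eps^2|\varphi|+(\eps^3f+\eps^4)|u|
\]
in the second. By the definition of $\overline{\mathcal O}$, they add $O(\eps^{1/10})\|z\|$ to $E$ on hangers and $o(1)\|z\|$ to $E$ on cables. Elsewhere they add $o(\eps)\|z\|$ to $\sum|\zeta|$ and $o(1)\|z\|$ to $\sum|\xi|$, except for the quadratic term on ring sides, which is treated in Step 4. We write $\mathsf o=o(1)(t+\|z\|)$.

\smallskip
\emph{Step 1: hangers.} In the first equation of \eqref{lin} we may replace $\varphi$ on an end edge by its value on the next edge, at a cost $O(\eps^{1/2})\|z\|$. Along the hanger the reference force changes by a relative amount $O(\eps^{3/4})$. Since $\gamma(f_2)\ge\eps^{5/8}$, we get $D_j=(I+O(\eps^{1/8}))D_1$. Summing \eqref{lin} twice and using $\eps J\le C\lambda$, we obtain
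\begin{equation}\label{affine}
\Big|u_j-u_0-\frac jJ(u_J-u_0)\Big|+|JD_1\varphi_1-(u_J-u_0)|\le C\big(E+\lambda^2\|u\|_\infty+\eps^{1/10}\|z\|\big).
\end{equation}

Let $\nu^\pm_i$ be the unit tangents, at its two ends, of the geodesic from $c_-(k,i)$ to $c_+(k,i)$. Let $u^\pm$ be the displacements of the two cables. By \eqref{affine} we may write $\varphi^{\rm side}_i=\mp q_i\nu_i^\pm$ on the cables, where
\begin{equation}\label{spring}
q_i=\kappa_i\big(\langle\nu_i^+,u_i^+\rangle-\langle\nu_i^-,u_i^-\rangle+O(E)+\mathsf o\big).
\end{equation}
Here $\kappa_i=1/(JP'(f_2))$ for active $i$, and $\kappa_i=0$ otherwise. The neglected force has size at most $C\eps^2f_1t+CL(t+\|z\|)f_2/J$. By \eqref{scales} it adds only $Cs^2t+\mathsf o$ to $E$ on the cables.

\smallskip
\emph{Step 2: cables.} Fix a sheet. Let $\beta$ be the largest displacement of its four cable ends, and let $E$ now be the largest value of $E$ on its cables and hangers. We claim that
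\begin{equation}\label{sheet}
\|u^\pm\|_\infty\le C(\beta+E)+\mathsf o .
\end{equation}

Let $p_i$ solve $f_1(p_{i+1}-2p_i+p_{i-1})=q_i$, with $p=0$ at both ends. The first differences of $\nu^\pm$ are $O(s/S)$, and so is the sum of the absolute values of its second differences. Summation by parts in the second equation of \eqref{lin} gives, with constant vectors $\mathsf c^\pm$,
\begin{equation}\label{force}
\varphi^\pm_i=\pm f_1\nu^\pm_i(p_{i+1}-p_i)+\mathsf c^\pm+O(f_1\mathsf e/S),
\end{equation}
where $\mathsf e=E+s(\|p\|_\infty+\|u^\pm\|_\infty)+\mathsf o$.

Insert this in the first equation and sum by parts again. The vector $f_1D_i\nu_i^\pm$ has total variation $O(s)$, and $D_i=(I+o(1))D_0$. The values at the two ends give $S|D_0\mathsf c^\pm|\le C(\beta+\mathsf e)$. Hence
\[
u^\pm_i=\pm f_1D_i\nu_i^\pm\,p_i+O(\beta+\mathsf e).
\]
Thus \eqref{spring} becomes $q_i=\kappa_i\big(a_ip_i+O(\beta+\mathsf e)\big)$, with $1\le a_i\le C$. The lower bound holds because hangers and cables meet at angles between $60^\circ$ and $120^\circ$.

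A positive maximum of $p$ is attained at some $i$ with $q_i<0$. There $p_i\le C(\beta+\mathsf e)$. Minima are treated in the same way. For small $s$ this proves \eqref{sheet}, and the same bound for $p$.

We have $\kappa_i/f_1\le\eps^{3/2}$. Interpolation therefore bounds the first differences of $p$ by $C\eps^{3/4}(\beta+E+\mathsf o)$. Also $|\mathsf c^\pm|\le Cf_1(\beta+\mathsf e)/(\gamma(f_1)S)$. Since $\beta\le L\|z\|$, the forces on cables contribute only $\mathsf o$ to $\|z\|$. For $|i|>S$ the function $p$ is affine, with slope at most $C\|p\|_\infty/(\delta S)$. So by \eqref{force} and \eqref{scales},
\begin{equation}\label{ends}
\sum_{\text{cable ends of the group}}|\varphi|\le\eps\,\mathsf o .
\end{equation}

\smallskip
\emph{Step 3: stars.} Along an inner arm, \eqref{lin} gives $|u-u_Y|\le Cf_0t+\mathsf o$. Along a stay, the component of $\sum D_j\varphi_j$ in the direction of the stay is $O(\gamma(f_1))\|z\|$. The $N$ stays of a cable end have uniformly independent directions. Hence
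\begin{equation}\label{rigid}
|u-u_Y|\le Cf_0t+\mathsf o
\end{equation}
at each cable end. The transverse components of the same equations give $R|\varphi^\perp|/f_1\le Cf_0t+\mathsf o$ on the stays. Balance at the cable end gives the same bound for the longitudinal components. So \eqref{rigid} holds along the stays too. On inner arms, balance gives $R|\varphi|/\lambda\le\mathsf o$.

\smallskip
\emph{Step 4: rings.} By balance, $\varphi$ equals one vector $\varphi_*$ on all the sides of a ring, up to $C_*\eps L(t+\|z\|)$. Sum the first equation of \eqref{lin} around the ring. The matrix $\sum D_j$ is at least $R_0/C'$, and the quadratic remainder is at most $C'R_0^{1/2}|\varphi_*|+\mathsf o$. Here $C'$ does not depend on $R_0$. For large $R_0$ we get $|\varphi_*|\le C't/R_0+\mathsf o$. So the oscillation of $u$ on the ring is at most $C't+\mathsf o$.

\smallskip
\emph{Step 5: the frame.} Let $\bar u$ be the family of displacements of the distinguished vertices and the stars. Frame edges have small $g$-length, so we can sum \eqref{lin} as in Step 1. Using Steps 3 and 4, on each long rope we obtain $\|u\|_\infty\le C|\bar u|+C_*t+\mathsf o$ and
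\[
\varphi=\kappa\,(B\bar u)\,\nu+O(\eps f_0|\bar u|)+O(C_*\eps t)+\eps\,\mathsf o,\qquad\kappa\asymp\eps f_0/\gamma(f_0).
\]
Here $\nu$ is the direction of the rope. The implicit constants depend on the frame but not on $f_0$.

Add the balance equations over each ring, and over each star together with its inner arms, stays and cable ends. Use \eqref{ends}, and take the scalar product with $\bar u$. The term $X-X^0$ drops out by orthogonality. By rigidity $|\bar u|\le C''|B\bar u|$, with $C''$ independent of $f_0$. Hence
\[
|\bar u|^2\le C''\gamma(f_0)|\bar u|^2+(C_*t+\mathsf o)|\bar u| .
\]
For small $f_0$ this gives $|\bar u|\le C_*t+\mathsf o$. It follows that $|X-X^0|$, and $|\varphi|$ on long ropes, are at most $\eps(C_*t+\mathsf o)$.

Now \eqref{rigid}, \eqref{sheet} and \eqref{affine} give $|u|\le C_*t+\mathsf o$ everywhere. They also bound $J|D\varphi|$ on hangers by the same quantity. Balance at the end beads controls the end edges. Collecting all the bounds, $\|z\|\le\frac14t+\mathsf o$, and the proposition follows.
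\end{proof}

\subsection{Existence of an equilibrium}
The hangers of the remaining groups have at least $(1-C\delta)|M|\eps^{-N}/\det$ vertices, where $\det$ is the covolume of the lattice. For small $\delta$ this exceeds $V/(\omega_N\eps^N)$. One group has $O(\eps^{-2}\lambda^{-0.1})=o(\eps^{1-N})$ vertices. We discard further groups until the total number $K$ of vertices satisfies
\[
K\omega_N\eps^N=V(1+o(\eps)).
\]
The sum $\sum_v(f_v+\mu_v)$ is $o(\eps)K$. Indeed, hangers contribute a relative amount $O(f_2+f_1/J)$, cables and stays contribute $O(f_1/J)$, and frames contribute $O(\eps\lambda^{0.1})$.

Apply Proposition~\ref{glue} to the union of all the graphs, with $\eps$ replaced by $\eps'=\eps(1+\tau\eps)$, where $|\tau|\le1$. In the units of $g_\eps$ this changes each $\xi_{vw}$ by $\tau\eps$ times the edge vector, up to $O(\eps^2)$, and each $\zeta_v$ by $O(\eps^4)$. We include these changes in $\mathcal R^*=(\xi^*,\zeta^*)$, which remains admissible.

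Let $\mathcal V$ be the $g_{\eps'}$-volume enclosed by $\Sigma$, and define $\tau^*$ by $\eps^N(1+\tau^*\eps)^N\mathcal V=V$. By Proposition~\ref{glue}(2), $\tau^*=o(1)$. Extend $\tau^*$ continuously, with the same bound, from the closed set where $\Sigma$ is defined. Consider
\begin{equation}\label{homotopy}
\mathcal R(z)-\mathcal R(z^0)=t\big(\mathcal R^*-\mathcal R(z^0)\big),\qquad\alpha=t\alpha^*,\qquad\tau=t\tau^* .
\end{equation}
Here $z$ ranges over the product of the sets $\overline{\mathcal O}$. The variable $\alpha$ ranges over $2\mathcal A$, which we retract onto $\mathcal A$.

By Proposition~\ref{apriori} there are no solutions on the boundary. For $t=0$ the only solution is $(z^0,0,0)$. Every sufficiently small family is admissible, so the same proposition gives $\|z\|\le C(\eps)|\mathcal R(z)-\mathcal R(z^0)|$ near $z^0$. Hence this solution is nondegenerate and the Brouwer degree is $\pm1$. So \eqref{homotopy} has a solution for $t=1$.

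The corresponding $\Sigma$ has $H=n$, except possibly at the distinguished vertices. On the closed hypersurface belonging to one group, $\int(H-n)\langle X,\nu\rangle=0$, because $X$ is a Killing field. On $\Sigma_v$ we have $X=X(x_v)+O(\eps\sup|X|)$. Proposition~\ref{glue}(1) and \eqref{final} below then give
\[
\sum_{v\text{ distinguished}}|X(x_v)|^2\le C_*\eps\sup|X|^2 .
\]
By rigidity $X=0$. Thus $\Sigma$ is smooth, encloses $g$-volume $V$, and has $g$-mean curvature $n/\eps'=n/\eps+o(1)$.

\subsection{Embeddedness}
We check condition (3) of Proposition~\ref{glue}. Since $f_0$ is small, a distance of at least $2+\eta$ suffices. One kind of pair will need a finer estimate. Recall that all displacements are bounded by $C_*$.

\emph{Frames.} Where ropes meet, the angles exceed $60^\circ$ by a fixed margin. This separates nearby vertices. In a ring, pieces without a common endpoint are at a distance proportional to $R_0$, while the oscillation of $u$ is bounded independently of $R_0$. Away from rings and stars, the genericity conditions of \S\ref{choice} separate the edges of one frame from each other and from the cables of their own group. Frames do not approach hangers. Lemma~\ref{avoid} separates each frame from the frames, cables and stays of the other groups. It also separates the stays of different groups.

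\emph{Stays.} By \eqref{rigid}, the vertices of a group within distance $O(R)$ of one of its stars move by a common translation, up to $Cf_0+o(1)$. At this scale the layer is flat. Stays and arms leave it transversally, and its cables are at least $d_0/2$ apart. So for large $d_0$ a stay avoids all cables but its own. Stays attached to one arm lie in disjoint slabs perpendicular to it. Stays attached to different arms lie within $O(m)$ of different half-planes, whose common boundary is the line through the star in the cable direction. They come near this line only at their cable ends, and distinct cable ends are at least $\lambda^{-1.25}\gg m$ apart. For the same reason a stay avoids the other arms.

\emph{Bundles.} Different plates, different groups and different bundles are separated by distances tending to infinity. So it remains to consider one bundle together with the cables of its group.

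Subtract the systems \eqref{lin} of two sheets of the group, on their common range of $i$. Their hangers have the same numbers $J$. Their reference forces and frames differ by relative amounts $O(\eps^{9/10})$, which produces only terms of the size of the remainders. For the difference we have $E=o(1)$ on hangers, by \eqref{better} and because the durations differ by $o(1)$. We have $E\le Cs$ on cables, and $\beta\le Cf_0+o(1)$ by \eqref{rigid}. By Steps 1 and 2, the displacements of corresponding vertices differ by at most $C(s+f_0)+o(1)$.

Along a cable or a hanger the increments of $u$ are $o(1)$. By \eqref{affine}, applied to a difference, the same holds between consecutive hangers. So, on any bounded range of indices $(k,i,j)$, the vertices form a copy of part of the lattice, with distortion $C(s+f_0)+o(1)$. By Lemma~\ref{lattice}, nonadjacent vertices are more than $2+\eta$ apart, with one exception: the vertices $(k,i,j)$ and $(k,i+1,j)$ of consecutive hangers, whose difference corresponds to $e$.

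\emph{Consecutive hangers.} Let $y_j$ be the vector between these two vertices. Repeat Step 1 with the first actual hanger as the reference and the second as its perturbation. The terms in $\tau\eps$ cancel to leading order. So \eqref{better} and \eqref{affine} give
\[
y_j=\Big(1-\frac jJ\Big)y_0+\frac jJ\,y_J+O(f_1+\lambda^2).
\]
The vectors $y_0$ and $y_J$ are cable edges, so their lengths are at least $2+\gamma(f_1)/C$. The two cables are nearly parallel: $|y_J-y_0|\le C\lambda$. Hence
\[
|y_j|\ge2+\gamma(f_1)/C-C_*(f_1+\lambda^2).
\]
At interior vertices of hangers, $\sigma_v\le C(f_1+\gamma(f_2))$. The last relation of \eqref{scales} gives condition (3) in this case as well.

Thus $\Sigma$ is an embedded boundary. Taking $\eps=n/H_0$ proves Theorem~\ref{main}.\qed

\subsection{The diffuse problem}

\begin{proof}[Proof of Theorem~\ref{diffuse}]
A solution of $(\mathrm P_V)$ is \emph{volume nondegenerate} if its Jacobi operator, projected on the functions of mean zero, is invertible. Pacard and Ritor\'e \cite{PR} proved that such a solution is the limit of solutions of \eqref{CH}, defined for all small $\ell$, whose energies converge to a fixed multiple of its area. So it suffices to show that the set $\mathcal G_k$ of metrics with at least $k$ such solutions of volume fraction $\theta$ is open and dense.

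Openness follows from the implicit function theorem. Given $g\in\mathcal G_{k-1}$, Theorem~\ref{main} provides a further solution $\Omega$. Replace $g$ by $e^{2t\phi}g$, where $\phi=\dist(\cdot,\partial\Omega)^2$ near $\partial\Omega$. Restore the volume fraction by a small conformal change away from $\partial\Omega$. Then $\Omega$ is still a solution, and its Jacobi operator is shifted by a nonzero constant times $t$. So $\Omega$ is volume nondegenerate for small $t\ne0$, while the earlier solutions persist. Density follows by induction on $k$.
\end{proof}

\appendix
\section{Auxiliary results: the gluing construction}\label{app}

We prove Proposition~\ref{glue}. The constants do not depend on the graph, whose degree is bounded by the angle condition. We fix a small radius $\rho$, then a large $K$, and then $f_*$. Here $o(1)$ refers to $f_*\to0$. Near a neck, $r$ is the distance from its axis; elsewhere $r\asymp1$. All bounds include scale invariant H\"older norms.

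\smallskip
\emph{Step 1: the approximate solution.} The parameter $\alpha$ consists of three vectors for each edge:
\[
|\beta_{vw}|\le f_{vw}\max\{\mu_v,\mu_w\},\qquad|d_{vw}|\le K\mu_v,\qquad|d_{wv}|\le K\mu_w .
\]
Put $\Psi_{vw}=\Phi_{vw}+\beta_{vw}$. Assume for now that $|\zeta_v|\le\mu_v$ at the straight vertices. By \eqref{weight}, the two marked forces $\Psi$ at such a vertex have sum $O(\mu_v)$.

In the normal chart at $x_v$, let the \emph{base} be the unit sphere if $v$ is not straight. If $v$ is straight, let it be the Delaunay bulge of the first marked force. For each edge at $v$ define a centre $c_{vw}$. It is $x_v$, unless $v$ is straight and the edge is not marked at $v$. In that case it is the centre of the unit sphere tangent to the base at the point whose normal is along $\Psi_{vw}$. Then $|c_{vw}-x_v|\le Cf_v\le C\mu_w$.

For each oriented edge take the Delaunay neck of force $\Psi_{vw}$, drawn in a normal chart at its own centre. Place it so that its first bulge is centred at $c_{vw}+d_{vw}$. Its second bulge is then centred at $c_{wv}+d'$, where $d'=-\xi_{vw}+O(\mu_v+\mu_w)$ if $|\xi_{vw}|\le1$. Define $\xi^*_{vw}=\xi_{vw}+d'-d_{wv}$. Then $\xi=\xi^*$ means $d'=d_{wv}$, which we now assume.

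Suppose the edge is unmarked at a straight vertex $v$. The base differs from its tangent sphere by a graph $T=O(f_vr^2)$. We add $T$ to the half of the neck on the side of $v$, cut off on $2\gamma\le r\le3\gamma$. In all cases we then interpolate between the half neck and the base on $\rho\le r\le2\rho$. This defines a closed hypersurface $\Sigma_0$.

Let $\eta_{vw}$ be the cutoff used in this interpolation, equal to $1$ for $r\le\rho$. Let $\vartheta_v\ge0$ be a cutoff on the sphere that vanishes on all the caps $r\le2\rho$ and equals $1$ outside the caps $r\le3\rho$. For $a,b\in\R^N$ put
\[
K_{v,a}=\vartheta_v\langle a,\cdot\rangle,\qquad K'_{vw,b}=(\Delta_{S^n}+n)\big(\eta_{vw}\langle b,\cdot\rangle\big).
\]
On a neck with $\mu_v\le\mu_w$ and $f=f_{vw}$, define
\[
\mathsf W=\begin{cases}\mu_wr^{3/2}&\text{on the side of }w,\\ \mu_vr^{3/2}+\mu_wfr^{5/2-n}&\text{on the side of }v.\end{cases}
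\]
Away from the necks put $\mathsf W=\mu_v$. By \eqref{weight} and $f\asymp\gamma^{n-1}$, these definitions match up to constants. We claim that
\begin{equation}\label{error}
H(\Sigma_0)-n=-\sum K'_{vw,d_{vw}}+O(\mathsf W/r^2),
\end{equation}
with a constant that is independent of $K$ once $f_*$ is small.

The metric contributes $O(\eps^2)$. The translations $d$ contribute the displayed sum, up to $o(1)K\mu_v$. The rest of the interpolation contributes $O(\mu_v)$, by Lemma~\ref{del}. Finally, the graphs of $Z_0$, $Z_f$ and $Z_0+T$ all have mean curvature $n$. So the error for $Z_f+T$ is bilinear in the derivatives of $Z_f-Z_0$ and $T$. Including the cutoff at $r\asymp\gamma$, it is $O(f_vfr^{1-n})$. This is $O(\mathsf W/r^2)$ because $\mu_w\ge f_v$.

\smallskip
\emph{Step 2: the linear problem.} Let $\mathcal L$ be the Jacobi operator of $\Sigma_0$. For $F=O(\mathsf W/r^2)$ we solve, linearly in $F$,
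\begin{equation}\label{linear}
\mathcal L\psi+\sum K_{v,a_v}+\sum K'_{vw,b_{vw}}=F,\qquad\psi=O(\mathsf W),\quad a_v,b_{vw}=O(\mu_v).
\end{equation}

Rescale a neck by $1/\gamma$ and identify it with part of the catenoid, matching the values of $r$. The formula for the slope in Lemma~\ref{del} shows that on $r\le\rho$ the two Jacobi operators differ by $O(\rho)$, in the scale invariant sense. The weight $\mathsf W$ is comparable to a sum of two weights of the types in Lemma~\ref{cat}. Split $F$ in the same proportion. For small $\rho$, Lemma~\ref{cat} and a Neumann series solve $\mathcal L\psi=F$ on $r\le\rho$. Cutting off, we reduce to the case where $F=O(\mu_v)$ is supported in $r\ge\rho/2$.

On the round sphere choose $a_v$ so that $(\Delta+n)\psi_v=F-K_{v,a_v}$ is solvable, and take the solution orthogonal to the kernel. Choose $b_{vw}$ so that $\psi_v-\langle b_{vw},\cdot\rangle=O(\mu_vr^2)$ at the pole of the edge. Cut off $\psi_v-\sum_w\eta_{vw}\langle b_{vw},\cdot\rangle$ at a small radius $\rho_1$, and transfer it to $\Sigma_0$. This solves \eqref{linear} with relative error $O(\rho_1^{1/2})+o(1)$. A second Neumann series gives an exact solution. The choices are equivariant, so the solution depends continuously on the parameters.

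\smallskip
\emph{Step 3: the nonlinear problem.} The normal graph of $\psi$ has mean curvature $H(\Sigma_0)-\mathcal L\psi+Q(\psi)$. For $\psi=O(\mathsf W)$ we have $Q(\psi)=O(\mathsf W^2/r^3)$, with the corresponding Lipschitz bound. Also $\mathsf W/r=o(1)$. By \eqref{error}, \eqref{linear} and the contraction principle, there is a graph $\Sigma$ with $\psi=O(\mathsf W)$ and
\begin{equation}\label{final}
H-n=\sum K_{v,a_v}+\sum K'_{vw,\,b_{vw}-d_{vw}},\qquad|b_{vw}|\le C_1\mu_v .
\end{equation}
The constant $C_1$ is independent of $K$. Take $K=C_1$ and put $d^*=b$.

\smallskip
\emph{Step 4: the fluxes.} Cut $\Sigma$ along the waists into pieces $\Sigma_v$. Span each waist by a disc, and let $\Omega_v$ be the enclosed regions. The flux $\hat\Phi_{vw}$ is defined by
\[
|S^{n-1}|\,\hat\Phi_{vw}=\int_{\rm waist}(\text{conormal})-n\int_{\rm disc}(\text{normal}),
\]
in the chart of the neck. For the exact Euclidean neck it equals $\Psi_{vw}$. So $|\hat\Phi_{vw}-\Psi_{vw}|\le Cf\gamma^{1/2}\max\{\mu_v,\mu_w\}$. Put $\beta^*=\Psi-\hat\Phi$. Then $\alpha^*=(\beta^*,d^*)\in\mathcal A$. When $\alpha=\alpha^*$ we have $\hat\Phi=\Phi$, and the last sum in \eqref{final} vanishes.

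For a coordinate field $\partial$ of the normal chart at $x_v$, the divergence theorem gives
\[
\int_{\Sigma_v}(H-n)\langle\partial,\nu\rangle=\int_{\Sigma_v}\Div_\Sigma\partial-n\int_{\Omega_v}\Div\partial-|S^{n-1}|\sum_w\langle\hat\Phi_{vw},\partial\rangle+O(\eps^2f_v).
\]
The tensor $\nabla\partial$ is $O(\eps^2)$, and its term of order $\eps^2$ is odd. So, for the unit ball, the first two terms on the right add up to $-|S^{n-1}|\eps^3\langle G(x_v),\partial\rangle+O(\eps^4)$. This defines $G$, which is linear in the derivative of the curvature tensor; compare \cite{Ye,BM}.

The position and the normal of $\Sigma_v$ differ from those of the unit sphere by $O(f_v+\mu_v)$ in $L^1$. Replacing the ball by $\Omega_v$ therefore costs $O(\eps^2(f_v+\mu_v))$. The total error defines $\zeta_v^*$, and it satisfies \eqref{star}. The map $a\mapsto\int K_{v,a}\nu$ has a uniformly bounded inverse. This proves (1). The same comparison proves (2).

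The maps $\xi^*,\zeta^*,\alpha^*$ have been defined on closed subsets of $\mathcal Z\times\mathcal A$. Extend them by Tietze's theorem, keeping their bounds. If $\xi=\xi^*$ and $\zeta_v=\zeta_v^*$ at the straight vertices, then \eqref{star} shows that the assumptions of Step 1 hold.

\smallskip
\emph{Step 5: embeddedness.} The region $\Omega_v$ lies in the ball of radius $1+C\sigma_v$ about $x_v$. So under the hypothesis of (3), nonadjacent regions are disjoint. Adjacent pieces can meet only in their common neck. For $r\le4\gamma$ that neck is a small perturbation of a catenoid.

For $4\gamma\le r\le\rho$, each half is the graph of a function $Z_f+U$. Here $U=O(\mu r^{3/2})$, with $\mu=\max\{\mu_v,\mu_w\}$. Both this graph and that of $Z_f$ have mean curvature $n$, in the respective metrics. The nonlinear terms of the graph equation are cubic. Hence
\[
\Delta U=O(\mu r^{1/2}+\mu\gamma r^{-3/2}).
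\]
As $\frac52$ and $\frac12$ are not indicial roots, this equation has a particular solution of size $O(\mu r^{5/2}+\mu\gamma r^{1/2})$. The remainder is harmonic and $O(\mu r^{3/2})$. Estimate its terms of degree at least two at $r=\rho$, and its other terms at $r=4\gamma$. This gives
\[
|U|\le C\mu(\gamma^{1/2}r+r^2)\le C\mu(\gamma+r^2).
\]
The unperturbed halves lie on opposite sides of the plane of the waist, at distance at least $(\gamma+r^2)/C$ from it. So the perturbed halves are disjoint. Thus $\Sigma$ is embedded and bounds $\bigcup_v\Omega_v$. This proves (3).\qed

\end{document}
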